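\documentclass{amsart}

\usepackage{amsfonts, amsmath, amsthm, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\zp}{\mathbb{Z}_p}
\newcommand{\qp}{\mathbb{Q}_p}
\newcommand{\cp}{\mathbb{C}_p}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\jt}{\tilde{\jmath}}

\title{Quantum K-theory and the prismatic cohomology of mirror families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that, for almost all $p$, the $q$-de Rham (prismatic) cohomology of the family mirror to a Calabi-Yau manifold $X$ is computed by the quantum K-theory of $X$. For the mirror quintic and every $p\geq 7$ this gives closed formulas for the $q$-Gauss-Manin connection and the prismatic Frobenius map.
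\end{abstract}

\section{Introduction}

The $p$-adic $B$-model of \cite{ksv} explains the integrality of instanton numbers through the Frobenius map on the cohomology of the mirror family. This map is determined by the Gauss-Manin connection and its value at the boundary point. For the mirror quintic, Shapiro \cite{sh1, sh2} computed the boundary value and found $\zeta_p(3)$ in it. Further families were treated in \cite{cos, bv}, and the answer is now understood as a $p$-adic Gamma class of the manifold on the $A$-side \cite{bps, blp}.

Each side of mirror symmetry has a refinement in which differential equations become $q$-difference equations. On the $B$-side it is the $q$-de Rham cohomology, predicted by Scholze \cite{scholze} and constructed by Bhatt and Scholze \cite{bs} as a case of prismatic cohomology. It specializes to both the crystalline and the $p$-adic \'etale cohomology. On the $A$-side it is the quantum K-theory of Givental and Lee \cite{lee}, whose invariants are Euler characteristics and so are integers by definition.

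There are indications that the two refinements are related. The closest work is that of Garoufalidis and Wheeler \cite{gw}. They construct classes in their version of Habiro cohomology and, for the quintic, meet a $q$-Picard-Fuchs equation known from quantum K-theory. Frobenius maps and Adams operations for the difference equations of quasimap K-theory are studied in \cite{smirnov, bailee}. As far as we know, the $q$-de Rham cohomology of a mirror family has not been identified with an $A$-model.

In the present paper we make this identification. Consider first the quintic, with instanton numbers $n_d$. Let $\ell$ and $\pt$ be the classes of a line and a point, and put
$$j^\flat=1+\sum_{d,r\geq 1}n_d\,Q^{dr}\left(d\ell\,\frac{q^r}{(1-q^r)^2}-\pt\,\frac{q^r(1+q^r)}{(1-q^r)^3}\right).$$
Then $(1-q)j^\flat$ is a value of the permutation-equivariant K-theoretic $J$-function. Let $\gamma$ be the substitution $Q\mapsto qQ$ followed by multiplication by $\mathcal{O}(-1)$. We show that for $p\geq 7$ the middle $q$-de Rham cohomology of the mirror quintic is the module with basis
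$$(1-q)^{3-i}(1-\gamma)^i j^\flat,\qquad 0\leq i\leq 3.$$
Its $q$-Gauss-Manin connection is $\gamma$, and its Frobenius map is
$$f(Q,q)\mapsto G(q)\,f(Q^p,q^p)$$
for an explicit characteristic class $G$. Shapiro's constant is the leading coefficient of $G$ at $q=1$ (Corollary \ref{quintic}).

Our results hold in any dimension $n\geq3$ and with any number of moduli. To a Calabi-Yau manifold $X$ as in Section \ref{prelim} we attach a $q$-difference module $N_X$, generated by a value of its $J$-function.\footnote{For $n\geq4$ the coefficients of the $J$-function are first multiplied by explicit $p$-adic units, which amounts to a change of the K-theoretic Euler class. For threefolds this is not needed.} Theorem \ref{aside} shows, without reference to a mirror, that $N_X$ carries a Frobenius map and a Galois action, that is, it is a Wach module. Theorem \ref{main} is the main result: \emph{if $Y$ is mirror to $X$ in the classical Hodge theoretic sense, then for all but finitely many $p$ the mirror isomorphism lifts to an isomorphism of $q$-difference modules between the $q$-de Rham cohomology of $Y$ and $N_X$.} The Frobenius and Galois actions match as well, up to a twist by a constant. The twist is trivial exactly when the boundary value of the crystalline Frobenius is the $p$-adic Gamma class.

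The reason is as follows. By a theorem of Givental and Tonita \cite{gt}, the poles of the $J$-function at an $m$-th root of unity are governed by quantum cohomology in the variables $Q^m$. So after the substitution $(Q,q)\mapsto(Q^p,q^p)$ and multiplication by $G$, the conditions on the poles at $p$-power roots of unity change only along $1+q+\dots+q^{p-1}=0$. This is how the Frobenius map of prismatic cohomology behaves. The integrality of K-theoretic invariants supplies a lattice, and a rigidity argument going back to Wach \cite{wach} identifies it with that of the mirror.

\section{Preliminaries}\label{prelim}

Let $X$ be a connected smooth complex projective variety of dimension $n\geq3$ with $c_1(X)=0$. Choose ample divisors $D_1,\dots,D_\rho$ that form a basis of the rational N\'eron-Severi group. A curve class is recorded by its degrees $d=(d_1,\dots,d_\rho)$. We write $Q^d=\prod Q_i^{d_i}$ and $|d|=\sum d_i$. For a divisor class $x$ put $\partial_xQ^d=\langle x,d\rangle Q^d$, and let $\partial_i=\partial_{D_i}$.

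Let $H=\bigoplus H^i$, with $H^i\subset H^{2i}(X,\Q)$, be the algebra generated by the $D_i$. The operator $\deg$ acts on $H^i$ by $i$, and $\Psi^a=a^{\deg}$. \emph{We assume that $H$ contains $\ch(T_X)$, that the Poincar\'e pairing is non-degenerate on $H$, and that $H[[Q]]$ is stable under the small quantum products $D_i*$.} This holds for every threefold with $H^2(X,\mathcal O)=0$, by hard Lefschetz, and for hypersurfaces of degree $n+2$ in $\mathbb{P}^{n+1}$. We identify K-classes with their Chern characters and fix a presentation
$$T_X^*=\sum_\alpha c_\alpha e^{-x_\alpha},\qquad c_\alpha\in\Q,\quad x_\alpha\in\textstyle\bigoplus\Z D_i.$$

Let $H_p$ be the $\zp$-algebra generated by the $D_i$. We call $p$ \emph{good} if $p\geq n+2$, all $c_\alpha$ lie in $\zp$, and the Poincar\'e pairing on $H_p$ is perfect. From now on $p$ is good. Then $H_p$ is spanned by line bundles and contains the Chern character and the Todd class of $T_X$. The three-point invariants of $X$ are integers \cite{rt}, so $D_i*$ preserves $H_p[[Q]]$.

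The quantum connection is $\nabla_i=\partial_i+D_i*$, and its Hodge filtration is $\Fil^j=\bigoplus_{i\leq n-j}H^i$. Let $S(Q,z)\in\End(H)[z^{-1}][[Q]]$ be the fundamental solution:
\begin{equation}\label{fund}(x-z\partial_x)\circ S=S\circ(x*-\,z\partial_x),\qquad S(0,z)=1.\end{equation}
Since $c_1(X)=0$, the coefficient of $z^{-k}$ in $S$ raises the degree by exactly $k$. We write $S(Q)=S(Q,-1)$.

\begin{definition}\label{mirror}
Let $M\geq1$ and $O=\Z[1/M][[Q_1,\dots,Q_\rho]][1/Q_1\cdots Q_\rho]$. A \emph{mirror} of $X$ is a smooth projective $O$-scheme $Y$ together with an isomorphism
$$H^n_{dR}(Y/O)^\chi\cong \Z[D_1,\dots,D_\rho]\otimes O$$
that takes the Gauss-Manin connection to $\nabla$ and the Hodge filtration to $\Fil$. Here $\Z[D_1,\dots,D_\rho]$ is a subring of $H$. The superscript denotes the eigenspace for a character $\chi$, with values $\pm1$, of a finite \'etale group scheme over $\Z[1/M]$ of invertible order acting on $Y$. After enlarging $M$ we may and do assume that the Hodge cohomology of $Y$ is projective and that the Hodge spectral sequence degenerates.
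\end{definition}

For a hypersurface of degree $n+2$ every $p>n+2$ is good, and the Dwork family
$$zx_0^{n+2}+x_1^{n+2}+\dots+x_{n+1}^{n+2}=x_0x_1\cdots x_{n+1}$$
is a mirror with $M=(n+2)!$. One takes the classes that are invariant under the diagonal symmetries and odd under $x_1\leftrightarrow x_2$, and substitutes for $z$ the inverse mirror map, which lies in $Q+Q^2\Z[[Q]]$ \cite{kr}. By the mirror theorem \cite{giv96, ck} the isomorphism sends the $i$-th derivative of the normalized holomorphic form to $\nabla^i1$, for $0\leq i\leq n$.

We will need a symmetric replacement for the Euler class $1-L$.\footnote{Averaging over the $(p-1)$-st roots of unity is the device behind Adams' splitting of $p$-adic K-theory.} Let $\xi\in\zp^\times$ be a primitive $(p-1)$-st root of unity, and put
$$\theta(L)=\prod_{i=1}^{p-1}\left(\frac{\xi^i(1-L)}{1-L^{\xi^i}}\right)^{1/(p-1)}\in 1+(L-1)\zp[[L-1]],\qquad \varepsilon(L)=\frac{1-L}{\theta(L)}.$$
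For $m$ a power of $p$ we have
\begin{equation}\label{theta}\varepsilon(L^\xi)=\xi\varepsilon(L),\qquad \prod_{\eta^m=1}\theta(\eta L)=\theta(L^m),\qquad \theta(e^y)\equiv\frac{e^y-1}{y}\bmod y^{p-1}.\end{equation}
The first two identities are checked on $(p-1)$-st powers, and the third follows from the first.

Finally, let $\mu=q-1$, $[p]=(q^p-1)/(q-1)$ and $A_0=\zp[[\mu]]$. Let $B$ be obtained from $A_0$ by inverting all $1-q^m$, $m\geq1$. By Weierstrass division,
\begin{equation}\label{weier}\text{an element of $B$ with no pole at any $p$-power root of unity lies in $A_0$.}\end{equation}
The same holds with $p$ inverted. At a root of unity $\zeta$ we always write $m$ for the order of $\zeta$, and expand in the coordinate $s$ given by $q=\zeta e^s$.

\section{General structures}

\subsection{Wach modules}
Let $R$ be the $p$-adic completion of $\zp[[Q]][1/Q_1\cdots Q_\rho]$, and let $A=R[[\mu]]$. This regular domain has endomorphisms
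$$\varphi:(Q,q)\mapsto(Q^p,q^p),\qquad \gamma_i:Q^d\mapsto q^{d_i}Q^d,\qquad \sigma_a:q\mapsto q^a\quad(a\in\zp^\times).$$
The following notion is a version of that in \cite{wach, abh}.

\begin{definition}
A \emph{Wach module} is a finite projective $A$-module $N$ with semilinear operators $\varphi,\gamma_i,\sigma_a$ such that:
\begin{enumerate}
\item $\varphi$ commutes with the other operators, the $\gamma_i$ commute, $\sigma_a\sigma_b=\sigma_{ab}$, and $\sigma_a\gamma_i=\gamma_i^a\sigma_a$ for integers $a$ prime to $p$;
\item $\gamma_i$ and $\sigma_a$ are trivial on $\bar N=N/\mu N$;
\item the cokernel of the linearization $\Phi:\varphi^*N\to N$ is killed by $[p]^n$.
\end{enumerate}
\end{definition}

The $R$-module $\bar N$ inherits $\varphi$ and has the connection $(\gamma_i-1)/\mu$. Let $K$ be the fraction field of the domain $A/[p]$. As $[p]$ divides $\varphi(\mu)$, we have $\varphi^*N\otimes_AK=\bar N\otimes_{R,\varphi}K$. Let $V_j$ be the subspace spanned by $\Phi^{-1}([p]^jN)$. A filtration of $\bar N$ by direct summands is called \emph{adapted} if $\Fil^j\otimes_{R,\varphi}K=V_j$ for all $j\geq0$.

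Put $\lambda=\varepsilon(q)$ and $\delta=\varphi(\lambda)/\lambda$. Then $A=R[[\lambda]]$, and the $\sigma_\xi$-invariants are $R[[\lambda^{p-1}]]$. The element $\delta$ is invariant, generates the ideal $([p])$, and is congruent to $p$ modulo $\mu$.

\begin{lemma}\label{divisible}
Let $N$ be a Wach module with an adapted filtration whose graded pieces are free. Choose a basis of $\bar N$ compatible with the filtration, with weights $k_l$, and lift it to a $\sigma_\xi$-invariant basis of $N$. Then the matrix of $\varphi$ is $U\cdot\mathrm{diag}(\delta^{k_l})$ with $U$ invertible over $R[[\lambda^{p-1}]]$.
\end{lemma}

\begin{proof}
An invariant lift exists by averaging, and the matrix $F$ of $\varphi$ in it is invariant. Let $r$ be the rank. We must show that the free lattices $P=F^{-1}A^r$ and $\mathrm{diag}(\delta^{-k_l})A^r$ coincide. They do after inverting $\delta$. Since $A$ is normal, it remains to compare them over the completed local ring at $(\delta)$. This ring is $K[[s]]$, where $q=\zeta e^s$ with $\zeta$ of order $p$, and $\sigma=\sigma_{1+p}$ acts on it $K$-linearly by $s\mapsto(1+p)s$.

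The matrix $C$ of $\sigma$ is $\sigma_\xi$-invariant and trivial modulo $\mu$, so $C\equiv1$ modulo $\lambda^{p-1}$. Hence $\varphi(C)\equiv1$ modulo $\delta^{p-1}$. As $\delta^nP\subset A^r\subset P$, the relation $C\sigma(F)=F\varphi(C)$ gives $\sigma(P)=\varphi(C)^{-1}P=P$. Thus the completion of $P$ is generated by vectors homogeneous in $s$, so it equals $\sum_j s^{-j}V_j[[s]]$. This is the claim.
\end{proof}

\begin{lemma}\label{rigid}
Let $N$ and $N'$ be as in Lemma \ref{divisible}. An isomorphism $\bar N\cong\bar N'$ that respects Frobenius, connection and filtration lifts uniquely to an isomorphism of Wach modules.
\end{lemma}

\begin{proof}
Lift the same basis to both modules. The matrices $F,F'$ of $\varphi$ satisfy $F'F^{-1}=1+\lambda^{p-1}h_0$ with $h_0$ a matrix over $R[[\lambda^{p-1}]]$. A lift commuting with $\sigma_\xi$ has the form $g=1+\lambda^{p-1}h$, and it commutes with $\varphi$ if and only if
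$$h=h_0+\delta^{p-1}F'\varphi(h)F^{-1}.$$
Since $n\leq p-2$, the matrix $\delta^{p-1}F^{-1}$ is divisible by $\delta$. So the right side is a contraction for the $(p,\mu)$-adic topology, and there is exactly one solution. By uniqueness $g$ commutes with every $\sigma_a$.

Identify $N$ with $N'$ by $g$, and let $\gamma,\gamma'$ be the two actions of $\gamma_i$. They agree modulo $\mu^2$ because the connections agree. If they differ, then $\gamma'\equiv(1+\mu^kb)\gamma$ modulo $\mu^{k+1}$, with $k\geq2$ and $0\neq b\in\End(\bar N)$. Squaring gives $\gamma'^2\equiv(1+2\mu^kb)\gamma^2$, whereas conjugating by $\sigma_2$ gives $\gamma'^2\equiv(1+2^k\mu^kb)\gamma^2$. This is a contradiction.
\end{proof}

\subsection{The $q$-de Rham cohomology}
Let $Y$ be a mirror of $X$ and $p\nmid M$, and regard $Y$ over $R$. The pair $(A,([p]))$ is a prism, and $\varphi$ induces a map $R=A/\mu\to A/[p]$. Let $Y^{(1)}$ be the completed base change of $Y$ along this map. The $q$-de Rham cohomology $q\Omega_Y$ is the prismatic cohomology of $Y^{(1)}$ over $A$ \cite[\S16]{bs}. The automorphisms $\gamma_i$ and $\sigma_a$ of the prism fix the map $R\to A/[p]$, so they act on $q\Omega_Y$.

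\begin{lemma}\label{bside}
The module $N_Y=H^n(q\Omega_Y)^\chi$ is a Wach module. Its reduction is $H^n_{dR}(Y/R)^\chi$ with the crystalline Frobenius and the Gauss-Manin connection, and the Hodge filtration is adapted.
\end{lemma}

\begin{proof}
The assertions pass to direct summands, so we may omit $\chi$. The complex $q\Omega_Y$ is perfect, and the cokernel of $\Phi$ on $H^n$ is killed by $[p]^n$ \cite[Theorem 1.8]{bs}. The quotients $A/\mu$ and $A/\mu^2$ are crystalline prisms. By \cite[Theorem 5.2]{bs} the base change of $q\Omega_Y$ to each is, functorially, the crystalline cohomology of $Y$ modulo $p$. Therefore $q\Omega_Y/\mu$ is the de Rham cohomology with its Frobenius, $\gamma_i$ and $\sigma_a$ act trivially on it, and $(\gamma_i-1)/\mu$ is the Gauss-Manin connection.

The first page of the $\mu$-adic spectral sequence is torsion free, and $\sigma_2$ acts on its $k$-th column by $2^k$. So the sequence degenerates. It follows that each $H^i(q\Omega_Y)$ is projective, with reduction $H^i_{dR}(Y/R)$.

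The de Rham comparison \cite[Theorem 6.4]{bs} for $\varphi^*q\Omega_Y/[p]$ is the crystalline comparison along $A\xrightarrow{\varphi}A\to W(A/[p])$. This map kills $\mu$, so the comparison agrees with the identification used to define $V_j$. Under it the Nygaard filtration $\mathcal N^j$ of $\varphi^*q\Omega_Y$ maps to the Hodge filtration. Moreover, $\Phi$ carries $\mathcal N^j$ to $[p]^jq\Omega_Y$ and identifies $\mathcal N^j/\mathcal N^{j+1}$ with the $j$-th step of the Hodge-Tate filtration. For these facts see \cite[\S15]{bs}, \cite[\S5.2]{bl} and \cite{ll}.

Localize at $([p])$. The Hodge-Tate spectral sequence degenerates by a count of ranks. Hence $H^n(\mathcal N^j/\mathcal N^{j+1})$ injects into $[p]^jN_Y/[p]^{j+1}N_Y$, and its dimension is the codimension of $\Fil^{j+1}$. By induction on $j$, the image of $H^n(\mathcal N^j)$ in $\varphi^*N_Y$ is $\Phi^{-1}([p]^jN_Y)$. Thus $V_j\subset\Fil^j\otimes K$. On the other hand, $\Phi^{-1}([p]^jN_Y)/\Phi^{-1}([p]^{j+1}N_Y)$ embeds in $H^n(\mathcal N^j/\mathcal N^{j+1})$, and its dimension is the codimension of $V_{j+1}$. So the inclusions are equalities.
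\end{proof}

\subsection{Quantum K-theory}
Let $t\in K(X)\otimes\Q[[Q]]$ have no constant term. The permutation-equivariant $J$-function is
$$J(t)=1-q+t+\sum_{\beta,l,d}\phi_\beta\,Q^d\left\langle\frac{\phi^\beta}{1-qL},t,\dots,t\right\rangle^{S_l}_{0,1+l,d}.$$
Here $\phi_\beta,\phi^\beta$ are dual bases for the pairing $\chi(X,\,\cdot\otimes\cdot\,)$, and $L$ is the cotangent line at the first marked point. The bracket is the $S_l$-invariant part of a virtual Euler characteristic on the space of stable maps. It is a rational function of $q$ with poles at roots of unity.

To describe these poles we fix notation for Euler-Maclaurin asymptotics. Let $F=(F_r)_{r\in\Z/m}$ be power series in $y$ without constant term. The regularized value of $\sum_{r\geq1}F_r(y+rs)$ is
$$\Sigma_F(y)=-\sum_{r=1}^m\sum_{i\geq0}\frac{B_i(r/m)}{i!}(ms)^{i-1}F_r^{(i-1)}(y),$$
where $B_i$ are the Bernoulli polynomials and $F_r^{(-1)}=\int_0^yF_r$. Put $F[k]_r=F_{r+k}$. The generating function of the $B_i$ gives
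\begin{equation}\label{tele}\Sigma_F(y)-\Sigma_{F[1]}(y+s)=F_1(y+s).\end{equation}
Let $\psi(L)$ be one of $1-L$, $\theta$, $\varepsilon$; in the last two cases $m$ is a power of $p$. Let $F^\psi_r(y)$ be minus the logarithm of the quotient of $\psi(\zeta^re^y)$ by its leading term at $y=0$, and put
$$E^\psi_\zeta(s)=\exp\sum_{k=2}^n\ch_k(T_X^*)\,\Sigma_{F^\psi}^{(k)}(0).$$
Then $E_\zeta^{1-L}=E_\zeta^\theta E_\zeta^\varepsilon$. As $c_1(X)=0$, the class $E^\psi_\zeta$ equals $\exp\sum c_\alpha\Sigma_{F^\psi}(-x_\alpha)$ up to an invertible scalar power series in $s$.

Let $\T$ be a tangent space to the Lagrangian cone of the cohomological Gromov-Witten theory of $X$, written in the variable $z$. We denote by $\Psi^m\T$ the span, over power series in $s$ and $Q$, of the vectors $\Psi^mf(Q^m,mz)$ with $f\in\T$ and $z=ms$.

\begin{theorem}[Givental-Tonita, Givental]\label{adelic}
Let $j=1+\sum_{d\neq0}j_dQ^d$, where the $j_d$ are $K(X)\otimes\Q$-valued rational functions of $q$ that vanish at $\infty$ and have poles only at roots of unity. Suppose that $E_1^{1-L}\T$ reduces modulo $Q$ to the space of power series in $z$, and that the expansion of $j$ at every root of unity $\zeta$ lies in $E_\zeta^{1-L}\Psi^m\T$. Then $(1-q)j=J(t)$, where $t_d$ is the value of $(1-q)j_d$ at $q=\infty$.
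\end{theorem}

This is the sufficiency part of \cite[Theorem 1]{givX}, with all inputs equal, combined with the Coates-Givental description of the fake cone recalled in \cite[\S5]{gt}.\footnote{In the notation of \cite{givX}, $E^{1-L}_1$ is $\triangle$ and $E^{1-L}_\zeta$ is $\triangle_\zeta\Psi^m(\triangle)$, up to scalars. These operators are the Euler-Maclaurin asymptotics of products over $r\geq1$, as in \cite[\S\S5--6]{gt}.} The tangent space $\T_0$ at the origin of small quantum cohomology is spanned by the columns of the fundamental solution. We will also use that the cone is preserved by $\exp(P/z)$, for any polynomial $P$ without constant term in the operators $x-z\partial_x$ \cite{givE}.

\section{The series $j$ and its behavior near the roots of unity}

For a root of unity of order $m$, let $T_m$ be the span of $S(Q^m,ms)H$ over power series in $s$ and $Q$. Put $\hat x=x-s\partial_x$.

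\begin{lemma}\label{stable}
The lattice $T_m$ is preserved by $\hat x$, by $s^{-1}\hat x^k$ for $k>n$, and by multiplication of the coefficient of $Q^d$ by a scalar depending only on $d$ modulo $m$. It is closed under coefficientwise $s$-adic limits.
\end{lemma}

\begin{proof}
By \eqref{fund}, in the frame $S(Q^m,ms)$ the operator $\hat x$ becomes $x*-\,s\partial_x$, with the quantum product taken at $Q^m$. The first two claims follow since $(x*)^{n+1}=0$. The third holds because the frame is a series in $Q^m$. The last holds because each coefficient of $S(Q^m,ms)^{-1}f$ involves finitely many coefficients of $f$.
\end{proof}

\subsection{The choice of the input}
Let $\kappa(y)$ be the Taylor polynomial of degree $n$ of $\int_0^y\log\frac{e^v-1}{v}\,dv$. It is divisible by $y^2$. Put
$$U_m=\exp\Big(-\frac{1}{m^2s}\sum_\alpha c_\alpha\,\kappa(-m\hat x_\alpha)\Big).$$

\begin{lemma}\label{input}
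There is $t\in H^{\geq2}[[Q]]$ without constant term such that $j=J(t)/(1-q)$ has coefficients $j_d\in H^{\geq2}\otimes\Q(q)$ for $d\neq0$, and its expansion at each root of unity lies in $E_\zeta^{1-L}U_mT_m$.
\end{lemma}

\begin{proof}
Take the tangent space $\T=U_1\T_0$. By the homogeneity of $S$, the space $E_\zeta^{1-L}\Psi^m\T$ contains the columns of
$$M_\zeta=E_\zeta^{1-L}\,U_m\big(S(Q^m,ms)\big).$$
This matrix is a series in $Q^m$. The term $i=0$ of $\Sigma_{F^{1-L}}(y)$ is $\kappa(my)/m^2s$ modulo $y^{n+1}$, so the constant term of $M_\zeta$ is regular and invertible at $s=0$.

Consequently the requirement that $M_\zeta^{-1}j$ be regular prescribes the polar part of $j_d$ at $\zeta$ in terms of the earlier coefficients. This polar part is zero if $m>|d|$. There is thus a unique $H$-valued series $j=1+\sum j_dQ^d$, with $j_d$ vanishing at $\infty$ and regular away from the roots of unity, that meets all the requirements. It is defined over $\Q$ by uniqueness, and Theorem \ref{adelic} applies to it.

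Modulo $H^{\geq2}$ the matrices $M_\zeta$ have no poles, so $j_d$ and $t_d$ take values in $H^{\geq2}$. Finally, $Q^dU_mQ^{-d}U_m^{-1}$ is the exponential of a polynomial in $s$ and the $\hat x_\alpha$ without constant term. By Lemma \ref{stable} the space $U_mT_m$ is therefore a module over power series in $s$ and $Q$, and the last claim follows.
\end{proof}

\subsection{Changing the Euler class}
From now on $\zeta$ is a $p$-power root of unity in $\cp$, unless stated otherwise.

\begin{definition}
Let $\Lambda_\zeta=E^\varepsilon_\zeta T_m$ and
$$\jt=\sum_d\Theta_d\,j_d\,Q^d,\qquad \Theta_d=\prod_\alpha\prod_{r=1}^{\langle x_\alpha,d\rangle}\theta(e^{-x_\alpha}q^r)^{c_\alpha}\in(H_p\otimes A_0)^\times.$$
For $k<0$ the product $\prod_{r=1}^k$ means the inverse of $\prod_{r=k+1}^0$.
\end{definition}

\begin{lemma}\label{local}
The expansion of $\jt$ at $\zeta$ lies in $\Lambda_\zeta$.
\end{lemma}

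\begin{proof}
Let $F=F^\theta$. By \eqref{tele},
$$\prod_{r=1}^k\theta(e^yq^r)=\prod_{r=1}^k\theta(\zeta^r)\cdot\exp\big(\Sigma_{F[k]}(y+ks)-\Sigma_F(y)\big).$$
By \eqref{theta} the first factor on the right depends only on $k$ modulo $m$, and the term $i=0$ of $\Sigma_{F[k]}(y)$ is
$$\frac1{ms}\int_0^y\log\theta(e^{mv})\,dv\equiv\frac{\kappa(my)}{m^2s}\mod\frac{y^{n+1}}{s}.$$
The other terms of $\Sigma_{F[k]}$ form a power series in $y$ and $s$ without constant term, depending only on $k$ modulo $m$.

Now set $y=-x_\alpha$ and $k=\langle x_\alpha,d\rangle$. Then $y+ks$ is the action of $-\hat x_\alpha$ on the coefficient of $Q^d$. Hence multiplication by the $\Theta_d$ is the operator $(E_\zeta^\theta)^{-1}U_m^{-1}V$, where $V$ preserves $T_m$ by Lemma \ref{stable}. These factors commute with one another and with $E_\zeta^{1-L}$, so the result follows from Lemma \ref{input}.
\end{proof}

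\subsection{The $q$-Gamma class}
The classes $E_\zeta^\varepsilon$ are only formal series, but their ratios turn out to be expansions of a single $p$-adic function. For $m$ a power of $p$, let $\langle r\rangle$ be the representative of $r$ modulo $m$ in $[1,m]$. Mazur's $\zp$-valued measure $\nu$ on $\zp$ \cite[Chapter 2]{lang} satisfies
\begin{equation}\label{mazur}\int_{r+m\zp}v^{i-1}\,d\nu(v)=\frac{m^{i-1}}{i}\left(B_i\Big(\frac{\langle r\rangle}{m}\Big)-\xi^{-i}B_i\Big(\frac{\langle \xi r\rangle}{m}\Big)\right),\qquad i\geq1.\end{equation}
The case $i=1$ is its definition, and shows that $\nu(pW)=\nu(W)$ for compact open $W$.

\begin{definition}
For $2\leq k\leq n$ let $h_k(L)=-(L\,d/dL)^k\log\varepsilon(L)$ and $b_k=(\xi^{k-1}-1)^{-1}\in\zp^\times$. For $a\in\zp^\times$ put
\begin{align*}
G(q)&=\exp\sum_{k=2}^n b_k\,\ch_k(T_X^*)\int_{\zp^\times}h_k(q^r)\,d\nu(r),\\
G_a(q)&=\exp\sum_{k=2}^n b_k\,\ch_k(T_X^*)\int_{\zp}\big(h_k(q^r)-a^kh_k(q^{ar})\big)\,d\nu(r).
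\end{align*}
\end{definition}

The first integrand lies in $\mu^{-k}A_0$. The second lies in $A_0$, because $\varepsilon(L^a)/\varepsilon(L)$ is a unit of $\zp[[L-1]]$. Thus $(1-q)^{\deg}G$ and $G_a$ lie in $H_p\otimes A_0$. The class $G$ is a relative of Koblitz's $p$-adic $q$-Gamma function \cite{koblitz}. Recall also the $p$-adic Gamma class \cite{bps}, which for $c_1(X)=0$ is
$$\Gamma_p(X)=\exp\Big(-\sum_{k\geq3\text{ odd}}(k-1)!\,L_p(k,\omega^{1-k})\,\ch_k(T_X)\Big),$$
with $\omega$ the Teichm\"uller character.

\begin{lemma}\label{gamma}
Write $E_\zeta=E_\zeta^\varepsilon$.
\begin{enumerate}
\item The class $E_\zeta$ has no pole at $s=0$.
\item For $\zeta\neq1$ we have $E_\zeta(s)=G(q)\,E_{\zeta^p}(ps)$.
\item For all $\zeta$ we have $E_\zeta(s)=G_a(q)\,\Psi^aE_{\zeta^a}(as)$.
\item $G_\xi=1$, $G_{ab}(q)=G_a(q)\,\Psi^aG_b(q^a)$, and $G(q)G_a(q^p)=G_a(q)\,\Psi^aG(q^a)$.
\item The value of $(1-q)^{\deg}G$ at $q=1$ is $\Gamma_p(X)$.
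\end{enumerate}
\end{lemma}

\begin{proof}
Let $F=F^\varepsilon$. By \eqref{theta} we have $F_{\xi r}(\xi y)=F_r(y)$, so $F_r^{(l)}(0)=\xi^lF_{\xi r}^{(l)}(0)$. In particular $\sum_rF_r^{(k-1)}(0)=0$ for $2\leq k\leq n$. Hence the term $i=0$ of $\Sigma_F^{(k)}(0)$ vanishes, which proves (1).

Expand $F_r^{(k)}(rs)$ in powers of $s$ and integrate using \eqref{mazur}. The second Bernoulli term is $\xi^{k-1}$ times the first after the change of index $r\mapsto\xi r$. The result is $(\xi^{k-1}-1)\Sigma_F^{(k)}(0)$. In other words,
$$\Sigma_F^{(k)}(0)=b_k\int_{\zp}\Big(h_k(q^r)-\mathbf 1_{m\zp}(r)\frac{(k-1)!}{(-rs)^k}\Big)\,d\nu(r).$$
If $m>1$, split the domain into $\zp^\times$ and $p\zp$. Since $\nu(pW)=\nu(W)$, the second piece is the same expression for $(\zeta^p,ps)$. This proves (2). Subtracting $a^k$ times the expression for $(\zeta^a,as)$ cancels the second term of the integrand and proves (3).

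The first two identities in (4) follow from \eqref{theta} and the definition. For the third, both $G_a(q)/G_a(q^p)$ and $G(q)/\Psi^aG(q^a)$ are given by the formula for $G_a$ with the integral restricted to $\zp^\times$.

Finally, $(1-q)^kh_k(q^r)$ equals $(k-1)!\,r^{-k}$ at $q=1$. By \eqref{mazur},
$$b_k\int_{\zp^\times}r^{-k}\,d\nu=-\lim_i\,(1-p^{i-1})\frac{B_i}{i},$$
where $i\to1-k$ $p$-adically through large integers congruent to $1-k$ modulo $p-1$. The limit gives $L_p(k,\omega^{1-k})$ for odd $k$ and $0$ for even $k$. This proves (5).
\end{proof}

\begin{definition}\label{operators}
On $(H_p\otimes B[1/p])[[Q]]$ define
$$\gamma_if=e^{-D_i}q^{\partial_i}f,\qquad \varphi f=G(q)f(Q^p,q^p),\qquad \sigma_af=a^{-n}G_a(q)\,\Psi^af(Q,q^a).$$
We call $f$ \emph{integral} if it lies in $(H_p\otimes B)[[Q]]$.
\end{definition}

These operators preserve integrality. By Lemma \ref{gamma}(4) they satisfy the relations required of a Wach module. By Lemma \ref{stable}, $\gamma_i=\zeta^{\partial_i}\exp(-\hat D_i)$ preserves $\Lambda_\zeta$. By Lemma \ref{gamma}(2),(3) and the homogeneity of $S$,
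\begin{equation}\label{moves}\sigma_a\Lambda_{\zeta^a}=\Lambda_\zeta\ \text{ for all $\zeta$},\qquad \varphi\Lambda_{\zeta^p}\text{ spans }\Lambda_\zeta\ \text{ for $\zeta\neq1$}.\end{equation}

\subsection{Integrality}
Choose monomials $P_l$ in $\rho$ variables, with $P_0=1$, such that the $P_l(D)$ form a basis of $H_p$.

\begin{theorem}\label{integral}
The series $\jt$ is integral.
\end{theorem}

\begin{proof}
First suppose that $t_e\in H_p$ for all $|e|<|d|$. We claim that $j_d-t_d/(1-q)$ is integral. Pair it with a line bundle and expand at $q=0$. Each Taylor coefficient is a polynomial in the coefficients of the $t_e$, written as combinations of line bundles. When these coefficients are integers, its value is an Euler characteristic and hence an integer. By continuity it is $p$-integral when they are $p$-integral. The pairing is a rational function whose denominator divides a product of factors $1-q^r$, so it lies in $B$. The claim follows because the K-theoretic pairing on $H_p$ is perfect.

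It remains to show that the $t_d$ lie in $H_p$. The series $v_l=P_l(1-\gamma)\jt$ lie in every $\Lambda_\zeta$, and their constant terms form a basis of $H_p$. By Lemma \ref{gamma}(1) they form a basis of every $\Lambda_\zeta$. Let $\sigma=\xi^n\sigma_\xi$, so that $\sigma f=\Psi^\xi f(Q,q^\xi)$. By \eqref{moves} and \eqref{weier},
$$\sigma\jt=\sum_l a_lv_l,\qquad a_l\in A_0[1/p][[Q]],$$
where $a_0$ has constant term $1$ and the other $a_l$ have constant term $0$.

Assume by induction that $t_e$ and the coefficients $a_{l,e}$ are integral for $|e|<|d|$. Put $v=\Theta_dt_d$. Comparing the coefficients of $Q^d$ and using the claim, we find that
$$\beta=\sigma\Big(\frac{v}{1-q}\Big)-\frac{v}{1-q}-\sum_la_{l,d}\,P_l(1-e^{-D})$$
is integral. The function $(1-q)\beta$ has no poles, so it lies in $H_p\otimes A_0$. Its value at $q=1$ is $(\xi^{\deg-1}-1)\,v|_{q=1}$. Now $v$ takes values in $H^{\geq2}$, and $\xi^{i-1}-1$ is a unit for $2\leq i\leq n$. Hence $v|_{q=1}$ and $t_d$ lie in $H_p$. The same equation and \eqref{weier} then give $a_{l,d}\in A_0$, which completes the induction.
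\end{proof}

\section{The module $N_X$ and the case of $q=1$}

At $q=1$ we use a different lattice, which accounts for the Hodge filtration:
$$\R=\bigoplus_i(1-q)^{n-i}H^i\otimes\qp[[\mu,Q]].$$
We identify $\R/\mu\R$ with $H\otimes\qp[[Q]]$ by $(1-q)^{n-i}h\mapsto h$ for $h\in H^i$. Multiplication by a class of positive degree sends $\R$ to $\mu\R$. Hence $E_1^\varepsilon$, $\gamma_i$ and $\sigma_a$ preserve $\R$ and act trivially on $\R/\mu\R$. The operators $S(Q,s)$, $(\gamma_i-1)/\mu$ and $\varphi$ also preserve $\R$. On $\R/\mu\R$ they induce respectively
\begin{equation}\label{induced}S(Q),\qquad \partial_i+D_i,\qquad h\mapsto\Gamma_p(X)\,p^{n-\deg}h(Q^p).\end{equation}

\begin{definition}
Let $N^+$ be the $A_0[[Q]]$-module of integral series whose expansion lies in $\R$ at $q=1$ and in $\Lambda_\zeta$ at every $\zeta\neq1$. Put $N_X=N^+\otimes_{A_0[[Q]]}A$.
\end{definition}

\begin{theorem}\label{aside}
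For every good prime $p$, the module $N_X$ is free with basis
$$w_l=(1-q)^{n-\deg P_l}P_l(1-\gamma)\,\jt,$$
and the operators of Definition \ref{operators} make it a Wach module. Its reduction is $H_p\otimes R$ with the quantum connection and the Frobenius map
$$\varphi_X(h)=S(Q)^{-1}\,\Gamma_p(X)\,p^{n-\deg}\,S(Q^p)\,h(Q^p).$$
The filtration $\Fil$ is adapted.
\end{theorem}

\begin{proof}
\emph{The basis.} By Lemma \ref{local} and Theorem \ref{integral}, the $w_l$ lie in $N^+$. Their constant terms show that they form a basis of $(H_p\otimes B)[[Q]]$, of $\R$, and of each $\Lambda_\zeta$ with $\zeta\neq1$. So the coordinates of an element of $N^+$ lie in $B[[Q]]$ and have no poles. By \eqref{weier} they lie in $A_0[[Q]]$.

\emph{The reduction.} The operators $\gamma_i$ and $\sigma_a$ preserve $N^+$. They are trivial on $N^+/\mu N^+$, which embeds in $\R/\mu\R$. Since $\jt\in\Lambda_1$ and its component in $H^0$ is $1$, the image of $(1-q)^n\jt$ in $\R/\mu\R$ is $S(Q)1$. By \eqref{induced} and \eqref{fund} the image of $w_l$ is $S(Q)P_l(\nabla)1$. The $P_l(\nabla)1$ form a basis of $H_p[[Q]]$. Thus $S(Q)^{-1}$ identifies $N^+/\mu N^+$ with $H_p[[Q]]$, and it turns the last two operators in \eqref{induced} into $\nabla_i$ and $\varphi_X$.

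\emph{The Frobenius map.} The $\varphi(w_l)$ form a basis of $(H_p\otimes B)[[Q]]$ and of $\R$. By \eqref{moves} they form a basis of $\Lambda_\zeta$ whenever $m>p$. Now let $m=p$, so that $q^p=e^{ps}$. Here the $\varphi(w_l)$ form a basis of
$$\R'=\bigoplus_i s^{n-i}H^i\otimes\cp[[s,Q]].$$
Indeed $G$ is regular at $\zeta$, so $G$ and $E^\varepsilon_\zeta$ preserve $\R'$ and are trivial on $\R'/s\R'$. The frame $E_\zeta^\varepsilon S(Q^p,ps)$ of $\Lambda_\zeta$ also preserves $\R'$. Hence $s^n\Lambda_\zeta\subset\R'\subset\Lambda_\zeta$.

If $F$ is the matrix of $\varphi$ in the basis $w_l$, it follows that $F$ and $[p]^nF^{-1}$ have entries in $B[[Q]]$ without poles. By \eqref{weier} these entries lie in $A_0[[Q]]$. So $N_X$ is a Wach module.

\emph{The filtration.} The subspaces $V_j$ commute with any extension of the discrete valuation ring at $([p])$ that keeps its uniformizer. So we may compute them from the expansions at a root $\zeta$ of order $p$. In the frame just used, $N^+$ spans the standard lattice and $\varphi(N^+)$ spans $\R'$. If $f\in N^+$ reduces to $h\in H_p[[Q]]$, then in this frame $\varphi(f)\equiv(-ps)^{n-\deg}h(Q^p)$ modulo $s\R'$. Therefore $V_j$ is spanned by the $H^i$ with $n-i\geq j$.
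\end{proof}

\begin{remark}
By Lemma \ref{divisible}, the matrix of $\varphi_X$ multiplied on the right by $p^{\deg-n}$ is invertible over $\zp[[Q]]$. For threefolds this is the $p$-integrality of instanton numbers; compare \cite{ksv, blp}.
\end{remark}

\section{Calculation of the prismatic cohomology of the mirror}

The modules $N_X$ and $N_Y$ have the same reduction as filtered connections. To apply Lemma \ref{rigid} we must compare the two Frobenius maps.

\subsection{The boundary value}
Let $C\subset H$ be the graded subalgebra of classes whose cup product commutes with all the $D_i*$. Such classes also commute with $S$. Put $C_p=(C\otimes\qp)\cap H_p$.

\begin{lemma}\label{horizontal}
Every horizontal endomorphism of $(H_p\otimes R,\nabla)$ has the form $S(Q)^{-1}bS(Q)$ with $b\in H_p$. For all but finitely many $p$ one has $b\in C_p$.
\end{lemma}

\begin{proof}
Write the endomorphism $v$ as a series $\sum v_dQ^d$ over $d\in\Z^\rho$. It satisfies $\partial_iv=-[D_i*,v]$, and $D_i*$ raises the degree by one. Induction on the degree of the components of $v$ shows that $v$ is a power series and is determined by $v_0$. The operator $v_0$ commutes with the $D_i$, so it is multiplication by a class $b\in H_p$. This proves the first statement.

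Let $W$ be the set of $b\in H_p$ for which $S^{-1}bS$ has bounded coefficients. It is saturated in $H_p$ and contains $C_p$. Conjugation by $\varphi_X$ preserves $W[1/p]$ and acts on it as $p^{-\deg}$, so $W$ is graded.

Let $S_1=\sum S_{1,d}Q^d$ be the part of $S(Q)$ that raises the degree by one. By the Remark above, $S_1(Q)-S_1(Q^p)/p$ has coefficients in $\End(H_p)$. For homogeneous $b\in W$ the commutators $z_d=[b,S_{1,d}]$ are bounded, and $z_{pd}-z_d/p\in\End(H_p)$. If some $z_d$ were not in $p\,\End(H_p)$, the $z_{p^id}$ would be unbounded. So every $z_d$ lies in $p\,\End(H_p)$.

Since $\partial_iS_1=D_i*-\,D_i$, finitely many of the maps $b\mapsto[b,S_{1,d}]$ are jointly injective on $H/C$. For all but finitely many $p$ they remain so modulo $p$. For these primes $W\subset C_p+pH_p$. Hence $W=C_p+pW$, and $W=C_p$.
\end{proof}

\begin{lemma}\label{twist}
For $u\in C_p^\times$ there is a Wach module $N_X(u)$ that equals $N_X$ as a module with operators $\gamma_i$, has the same adapted filtration, and whose reduction has Frobenius map $u\varphi_X$. Moreover $N_X(1)=N_X$.
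\end{lemma}

\begin{proof}
The algebra $\mathcal C=\bigoplus_i\lambda^{-i}C_p^i\otimes\zp[[\lambda^{p-1}]]$ acts on $N^+$ and commutes with the $\gamma_i$. Put $\tilde u=\lambda^{-\deg}u\in\mathcal C^\times$. It acts as $u$ on the reduction. Write $\tilde u^{(a)}=\Psi^a\tilde u(q^a)$. Since $\sigma_a(\lambda)/\lambda$ is $\sigma_\xi$-invariant with constant term $a$, the ratio $\tilde u/\tilde u^{(a)}$ lies in $1+\lambda^{p-1}\mathcal C$.

As $n\leq p-2$, the substitution $q\mapsto q^p$ maps $\lambda^{p-1}\mathcal C$ into $\delta\lambda^{p-1}\mathcal C$. So there is a unique $u_a\in1+\lambda^{p-1}\mathcal C$ with
$$u_a(q)=\frac{\tilde u}{\tilde u^{(a)}}\,u_a(q^p).$$
Replace $\varphi$ by $\tilde u\varphi$ and $\sigma_a$ by $u_a\sigma_a$. The displayed equation says that these commute, and the group law for the $u_a\sigma_a$ follows from uniqueness. The other conditions are unaffected.
\end{proof}

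\subsection{The comparison}

\begin{theorem}\label{main}
Let $Y$ be a mirror of $X$, and let $p\nmid M$ be a good prime. The crystalline Frobenius of $Y$ extends to $Q=0$, where it equals $u\,\Gamma_p(X)\,p^{n-\deg}$ for some $u\in H_p^\times$. For all but finitely many $p$ we have $u\in C_p^\times$. Whenever this is so, the mirror isomorphism lifts uniquely to an isomorphism of Wach modules
$$H^n(q\Omega_Y)^\chi\cong N_X(u).$$
In particular, $H^n(q\Omega_Y)^\chi$ and $N_X$ are then isomorphic as $q$-difference modules, and if $u=1$ the isomorphism also respects $\varphi$ and all the $\sigma_a$.
\end{theorem}

\begin{proof}
By Lemma \ref{bside} and Theorem \ref{aside}, both $N_Y$ and $N_X$ reduce to $(H_p\otimes R,\nabla,\Fil)$, and $\Fil$ is adapted for both. By Lemma \ref{divisible} the two Frobenius maps on the reduction satisfy $\varphi_Y=v\varphi_X$ for an automorphism $v$ of $H_p\otimes R$. Both maps are compatible with $\nabla$, so $v$ is horizontal. By Lemma \ref{horizontal}, applied to $v$ and its inverse, $v=S^{-1}uS$ with $u\in H_p^\times$, and $u\in C_p^\times$ for all but finitely many $p$. In that case $v=u$. Now apply Lemmas \ref{twist} and \ref{rigid}.
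\end{proof}

\subsection{Threefolds}
Let $n=3$ and $H^2(X,\mathcal O)=0$. Then $H^{\geq2}\subset C$, and the answer can be written in closed form. Let $n_d$ be the instanton numbers of $X$, which are integers \cite{ip}, and let $[d]\in H^2\subset H^4(X,\Q)$ be the class of a curve of degree $d$. Put
$$f_{d,r}=[d]\,\frac{q^r}{(1-q^r)^2}-\pt\,\frac{q^r(1+q^r)}{(1-q^r)^3},\qquad j^\flat=1+\sum_{d\neq0}\sum_{r\geq1}n_d\,f_{d,r}\,Q^{rd}.$$

\begin{theorem}\label{three}
We have $(1-q)j^\flat=J(t^\flat)$ with $t^\flat=-\sum n_d([d]+\pt)Q^d$. Theorem \ref{aside} holds with $j^\flat$ in place of $\jt$, and
$$\varphi(j^\flat)=j^\flat+(G-1)-\sum_{d\neq0}\sum_{p\nmid r}n_d\,f_{d,r}\,Q^{rd}.$$
\end{theorem}

\begin{proof}
By the multiple cover formula and the standard expression for the small $J$-function \cite{ck},
$$S(Q,z)1=1+\sum_{d\neq0}\sum_{r\geq1}n_d\,Q^{rd}\Big(\frac{[d]}{(rz)^2}+\frac{2\,\pt}{(rz)^3}\Big).$$
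At a root of unity of any order $m$, the function $f_{d,r}$ is regular unless $m\mid r$. In that case its polar part is $[d]/(rs)^2+2\,\pt/(rs)^3$. So $j^\flat-S(Q^m,ms)1$ is regular with values in $H^{\geq2}$. Since $S$ is the identity on $H^{\geq2}$, we get $j^\flat\in T_m$.

Primary invariants of non-zero degree with an insertion from $H^{\geq2}$ vanish. Hence $e^{\tau/z}\T_0$ is a tangent space to the cone for every $\tau\in H^{\geq2}$. Take $\T=e^{\tau/z}\T_0$ with $\tau=-\sum c_\alpha\kappa(-x_\alpha)$. Then $E_\zeta^{1-L}\Psi^m\T$ is $T_m$ multiplied by a regular class congruent to $1$ modulo $H^{\geq2}$, and so equals $T_m$. The first claim now follows from Theorem \ref{adelic}.

For the same reason $\Lambda_\zeta=T_m$ at $p$-power roots of unity. Thus $j^\flat$ is integral, lies in every $\Lambda_\zeta$, and is congruent to $1$ both modulo $Q$ and modulo $H^{\geq2}$. These are the only properties of $\jt$ used in the proof of Theorem \ref{aside}. The formula for $\varphi(j^\flat)$ holds because $f_{d,r}(q^p)=f_{d,pr}(q)$ and $(G-1)H^{\geq2}=0$.
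\end{proof}

\begin{remark}
The class $[d]+\pt$ is that of the structure sheaf of a smooth rational curve of degree $d$. The value $J(0)$ was predicted by Jockers and Mayr \cite{jm}, see also \cite{gs}, and established by Chou and Lee \cite{cl}. For the quintic, $J(0)/(1-q)$ is obtained from $j^\flat$ by adding $(r[d]+r^2\pt)/(1-q^r)$ to $f_{d,r}$. These extra terms do not satisfy $f_{d,r}(q^p)=f_{d,pr}(q)$, which is why we use the input $t^\flat$ rather than $0$.
\end{remark}

\begin{cor}\label{quintic}
Let $X$ be the quintic, $Y$ the Dwork family and $p\geq7$. Then $H^3(q\Omega_Y)^\chi$ is isomorphic, as a Wach module, to the module with basis $(1-q)^{3-i}(1-\gamma)^ij^\flat$, $0\leq i\leq3$, and the operators of Definition \ref{operators}.
\end{cor}

\begin{proof}
By Theorems \ref{main} and \ref{three} it suffices to check that $u=1$. Let $D$ be the hyperplane class. The parameter of \cite{sh1} is a fifth root of $-z$, so at the boundary its logarithmic derivative acts as $5D$. The Frobenius lifts $z\mapsto z^p$ and $Q\mapsto Q^p$ give the same boundary matrix, since $z=Q+O(Q^2)$.

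According to \cite{sh1}, this matrix sends $1$ to $p^3\big(1+\frac{24}{25}\Delta_3(5D)^3\big)$. By \cite{sh2}, $\Delta_3=L_p(3,\omega^{-2})/3$; see also \cite{bv}. So the image of $1$ is $p^3(1+40L_p(3,\omega^{-2})D^3)$. As $\ch_3(T_X)=-20D^3$, this equals $p^3\Gamma_p(X)$.
\end{proof}

Our argument does not cover the primes $p\leq n+1$, where Lemma \ref{rigid} is not available. It also uses only the roots of unity of $p$-power order, although the $J$-function has poles at all of them. We expect the remaining poles to describe the Habiro cohomology of the mirror, in line with \cite{gw}.

\end{document}
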